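\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newcommand{\Pf}{\noindent{\bf Proof.}\ }
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\En}{{\cal E}}
\newcommand{\Cl}{{\cal C}}
\newcommand{\Ex}{{\rm E}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Charge quantization and screening in the two dimensional Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two dimensional lattice Coulomb gas with finitely many pairs of
opposite charges is shown to have a Kosterlitz-Thouless phase only if
the charges are integer multiples of a common unit. If two charges have
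an irrational ratio, Debye screening holds at every temperature and for
all positive activities, with no Diophantine condition: the correlations
of the particles, and of arbitrary test charges, cluster exponentially.
Correspondingly, the Gaussian interface in a quasi periodic cosine
potential is localized and has a mass gap at all temperatures, as
predicted for the surfaces of ideal quasicrystals. Grounded and
insulating walls lead to the same particle correlations. In the second
case the state of the field is non regular, and it vanishes exactly on
the test charges which the gas cannot neutralize.
\end{abstract}

\section{Introduction}

A two dimensional gas of charges $\pm q$ is a plasma at high temperature
and a gas of neutral molecules at low temperature \cite{KT}. The same
transition, with the temperature inverted, describes the roughening of a
crystal surface \cite{CW}. The existence of the unscreened phase was
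proved by Fr\"ohlich and Spencer \cite{FS}. Debye screening was proved
near the Debye-H\"uckel limit, in three dimensions by Brydges, Federbush
and Imbrie \cite{B,BF,I} and in two dimensions by Yang \cite{Y}. For the
gas of integer charges associated with the Villain model, D'Alimonte and
Lammers \cite{DL} have recently obtained screening in the whole
complement of the Kosterlitz-Thouless phase.

The low temperature picture depends on the existence of a smallest
charge. By the energy-entropy argument, an object of charge $q$ is free
if $\beta q^2<8\pi$. If the gas contains two charges $q_1,q_2$ with an
irrational ratio, it can form composites of arbitrarily small charge
$n_1q_1+n_2q_2\neq0$. Some of them should then be free at any
temperature, and the transition should disappear. The corresponding
surface moves in a quasi periodic potential, and in this form the
conclusion goes back to the early work on quasicrystals, whose roughening
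temperature is predicted to be infinite \cite{HL,GL,LH,T}. The same
mechanism has been found, by perturbative renormalization, for quantum
Brownian motion \cite{FVLP}.

To our knowledge this prediction has not been proved, and the known
proofs of screening do not apply to it. Ref.~\cite{I} allows charges
which are not integrally related, but it concerns the weakly coupled gas
in three dimensions. Here the elementary charges are strongly coupled,
and screening is due to rare composites of many particles. The non
perturbative theory of height functions \cite{La} uses the invariance
under shifts of the height. A quasi periodic potential has no such
invariance, and it has infinitely many inequivalent wells whose depths
accumulate at the maximal one.

We prove the prediction for the charge symmetric gas of point particles
on $\Z^2$. If the charges are incommensurate, then at every temperature
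and for all positive activities the sine-Gordon field has an infinite
volume limit and its two point function decays exponentially. The same
holds for the clustering of the particle correlations and for the
effective interaction of arbitrary test charges (Proposition
\ref{main}). Together with Ref.~\cite{FS}, this shows that an unscreened
phase exists if and only if charge is quantized. More precisely, let
$q_*$ be the greatest common divisor of the charges, with $q_*=0$ in the
incommensurate case. The gas screens if $\beta q_*^2$ is below one
universal constant, and it does not screen if $\beta q_*^2$ is above
another, whatever the activities and the sizes of the charges. We do not
try to optimize these constants.

The proof has two parts. In the first, the duplicate variables of Ginibre
\cite{G,FP,MMP} are used to compare the gas with a gas of a single small
composite charge. The comparison is made once at each site and once more
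for the constant mode of a large block. It ends with an integer valued
Gaussian field, to which a Peierls argument applies (Sections 2 and 3).
This bounds the exponential moments of the field but gives no rate of
decay. In the second part the bound is turned into a mass gap by a
contour argument for the sign clusters of the field. That argument uses
only that the potential is even and bounded (Section 4).

For insulating walls, neutrality is imposed by an ergodic mean over the
constant mode of the field. We show that the resulting non regular state
agrees with the grounded one wherever it does not vanish (Proposition
\ref{neutral}). It follows that, for rationally independent frequencies,
the surface is smooth whatever the signs and the phases of the harmonics.

\section{Field representation and comparison structure}

The particles have charges $\pm q_j$, with $q_j>0$, and activities
$z_j>0$, $j=1,\dots,\nu$. We denote by $q_*$ the infimum of the positive
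elements of the group $\sum_j q_j\Z$. Thus $q_*=0$ exactly when some ratio
$q_i/q_j$ is irrational, and the charges are then called {\em
incommensurate}. We absorb the inverse temperature in the charges and put
\begin{equation}
\alpha_j=\sqrt\beta\,q_j,\qquad \Gamma=\sum_j\alpha_j\Z,\qquad
U(t)=2\sum_j z_j\cos\alpha_jt .
\end{equation}
Test functions on $\Z^2$ are real and finitely supported, and
$\ph(f)=(\ph,f)=\sum_x\ph_xf_x$. Distances $|x|$ are taken in the maximum
norm. We write $\En(\ph)=\sum_{xy}(\ph_x-\ph_y)^2=(\ph,-\Delta\ph)$, the
sum being over nearest neighbour bonds, and $\En_B$ for the sum over the
bonds contained in a set $B$.

For a finite set $\La$ with {\em grounded walls}, the Coulomb potential
$V_\La$ is the inverse of $-\Delta$ with zero boundary conditions. In the
presence of a test charge $a$, the partition function is
\begin{equation}\label{Xi}
\Xi_\La(a)=\sum_{n\geq0}\frac1{n!}\sum_{(x_k,j_k,\pm)_{k\leq n}}
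z_{j_1}\cdots z_{j_n}\,e^{-\frac12(\rho+a,V_\La(\rho+a))},\qquad
\rho=\sum_{k=1}^n\pm\alpha_{j_k}\delta_{x_k}.
\end{equation}
Let $\av{\cdot}_\La$ be the probability measure on real fields, vanishing
outside $\La$, with density proportional to
\begin{equation}\label{field}
\exp\Big(-\tfrac12\En(\ph)+\sum_{x\in\La}U(\ph_x)\Big).
\end{equation}
Expansion in the activities gives the sine-Gordon representation
\[
\Om_\La(a)\equiv\av{e^{i\ph(a)}}_\La=\Xi_\La(a)/\Xi_\La(0).
\]
The $n$ particle distribution functions are
$z_{j_1}\cdots z_{j_n}\Om_\La(\rho)$, with $\rho$ as in eq.(\ref{Xi}).

By a {\em weight} we mean a bounded, continuous, even function $F\geq0$
on a finite dimensional real vector space, not identically zero. We say
that $F$ {\em dominates} $F'$, and write $F\succeq F'$, if
\[
K(u,v)=F(u-v)\,F'(u+v)
\]
is a kernel of positive type. A weight with Gaussian decay defines a
probability measure $\av{\cdot}_F$. The next Proposition collects what we
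need of Ginibre's method \cite{G,FP,MMP}. For Gaussian sums over lattices,
the inequalities in iv) are due to Regev and Stephens-Davidowitz
\cite{RS}.

\begin{Proposition}\label{gin}
i) Domination is preserved by products, by linear substitutions, and by
integration over variables in which both weights have uniform Gaussian
decay.

ii) $e^{-(\ph,A\ph)}\succeq e^{-(\ph,A'\ph)}$ if $A\geq A'\geq0$, and
$e^{\lambda\cos t}\succeq e^{\lambda'\cos t}$ if
$\lambda\geq\lambda'\geq0$.

iii) Let $F\succeq F'$ have Gaussian decay, and let $\Om,\Om'$ be the
characteristic functions of their measures. Then
\begin{equation}\label{M}
M(a,b)=\Om\Big(\frac{a+b}2\Big)\,\Om'\Big(\frac{a-b}2\Big)
\end{equation}
is of positive type, $\Om\geq\Om'$, and
$\av{e^{\ph(f)}}_F\leq\av{e^{\ph(f)}}_{F'}$.

iv) Let $\Om$ be a real even function on a real vector space, with
$\Om(0)=1$, such that (\ref{M}) is of positive type for $\Om'=\Om$. Then
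$\Om\geq0$ and, for $k=1,2,\dots$,
\begin{equation}\label{RS}
\Om(a)^2\,\Om(b)^2\leq\Om(a+b)\,\Om(a-b),\qquad \Om(ka)\geq\Om(a)^{k^2}.
\end{equation}
\end{Proposition}

\Pf i). Products and pull backs of kernels of positive type are of
positive type. The kernel of the integrated weights is a positive multiple
of $\int K((u,u'),(v,v'))\,du'dv'$.

ii). The first kernel has the form $g(u)g(v)\exp 2(u,(A-A')v)$. The second
is $\exp[(\lambda+\lambda')\cos u\cos v+(\lambda-\lambda')\sin u\sin v]$.

iii). $M(a,b)$ is a positive multiple of
$\int K(u,v)e^{iu(a)-iv(b)}du\,dv$, so that it is of positive type.
Therefore
\begin{equation}\label{null}
0\leq M(a,a)+M(-a,-a)-2M(a,-a)=2\,(\Om(a)-\Om'(a)).
\end{equation}
By evenness, $\av{e^{\ph(f)}}_{F'}-\av{e^{\ph(f)}}_F$ is a positive
multiple of the non negative integral
$\int K(u,v)\sinh u(f)\sinh v(f)\,du\,dv$.

iv). One has $M(a,a)=\Om(a)$, and the first inequality is Schwarz'
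inequality for $M(a+b,a-b)$. If $\Om(a)>0$, its application to the pair
$ka,a$ gives by induction $\Om((k+1)a)\geq\Om(a)^{2k+1}\Om(ka)>0$. \QED

A zero boundary condition is the limit of a large mass term. Hence, for
$\La\subset\La'$,
\begin{equation}\label{mono}
\Om_\La(a)\geq\Om_{\La'}(a),\qquad
\av{e^{\ph(f)}}_\La\leq\av{e^{\ph(f)}}_{\La'}\leq e^{\frac12(f,V_{\La'}f)},
\end{equation}
where the last bound is the comparison with $U=0$. In the same way,
$\Om_\La$ increases with the activities and the exponential moments
decrease.

We now pass to weights on $\R$ which are sums of absolutely convergent
series $F(t)=\sum_\gamma\hat F(\gamma)e^{i\gamma t}$, with arbitrary real
frequencies. The integral is then replaced by the {\em ergodic mean}
${\cal M}=\lim_{T\to\infty}(2T)^{-1}\int_{-T}^Tdt$, and the characteristic
function by
\[
c_F(\gamma)={\cal M}(Fe^{i\gamma t})/{\cal M}(F)=\hat F(\gamma)/\hat F(0),
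\]
which vanishes outside a countable set. One non zero value of $c_F$ is
enough to produce a periodic weight dominated by $F$.

\begin{Proposition}\label{comp}
Let $F,F'$ be weights of this kind.

i) $F\succeq F'$ if and only if the kernel (\ref{M}) formed with
$c_F,c_{F'}$ is of positive type. In this case $c_F\geq c_{F'}$.

ii) Let $F\succeq F$, $\eps>0$ and $c_F(\eps)\geq r>0$. If $d_k\geq0$ and
$2\sum_{k\geq1}d_kr^{-k^2}\leq1$, then
\[
F(t)\succeq1+2\sum_{k\geq1}d_k\cos k\eps t .
\]
\end{Proposition}

\Pf i). Multiplying the two series, one finds that $K(u,v)$ is a positive
multiple of the absolutely convergent sum $\sum_{a,b}M(a,b)e^{iau-ibv}$.
Conversely, $M$ is recovered from $K$ by ergodic means in $u$ and $v$. Both
operations preserve positive type. The last statement follows from
eq.(\ref{null}).

ii). The right hand side is a weight, since $r\leq1$. The diagonal of the
corresponding kernel is $M(a,a)=c_F(a)$. Off the diagonal, $M(a,b)$
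vanishes unless $a-b=\pm2k\eps$ for some $k\geq1$. By i), eq.(\ref{RS})
holds for $c_F$. Applied to the pair $(a+b)/2$, $k\eps$, it gives
\[
0\leq M(a,b)=d_k\,c_F\Big(\frac{a+b}2\Big)\leq
d_k\,r^{-k^2}\sqrt{c_F(a)\,c_F(b)} .
\]
Thus, for any finitely supported $\xi$,
\[
\sum_{a,b}M(a,b)\,\xi_a\bar\xi_b\geq
\Big(1-2\sum_{k\geq1}d_kr^{-k^2}\Big)\sum_ac_F(a)|\xi_a|^2\geq0 .
\]
\QED

Two cases will be used. First, $e^U\succeq e^U$ by Proposition \ref{gin}.
All the terms of the expansion of $e^U$ have positive coefficients, so that
$r_\eps\equiv c_{e^U}(\eps)>0$ for every $\eps\in\Gamma$. Hence
\begin{equation}\label{site}
e^{U(t)}\succeq1+\kappa\cos\eps t,\qquad 0<\eps\in\Gamma,\quad
0\leq\kappa\leq r_\eps .
\end{equation}
In this sense each composite charge can be treated as a particle of small
activity. Second, let
\begin{equation}\label{Theta}
\Theta(t)=\sum_{k\in\Z}e^{-k^2+ikt}=\sqrt\pi\sum_{n\in\Z}e^{-(t-2\pi n)^2/4}.
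\end{equation}
Since $10/(9e)<0.41$ and $2\sum_{k\geq1}(0.41)^{k^2}<1$,
\begin{equation}\label{villain}
F\succeq F,\quad c_F(\eps)\geq\tfrac9{10}\qquad\Longrightarrow\qquad
F(t)\succeq\Theta(\eps t).
\end{equation}

\section{Block variables and localization}

We fix once and for all a number $w\geq2$ so large that
\begin{equation}\label{w}
\int_0^{2\pi}(1-\cos\theta)\,e^{w\cos\theta}d\theta\leq
\frac1{20}\int_0^{2\pi}e^{w\cos\theta}d\theta ,
\end{equation}
and we put $\eps_0=1/(2w)\leq1/4$. In this Section and in the next we
assume
\begin{equation}\label{S}
\beta q_*^2\leq\eps_0^2 ,
\end{equation}
so that we can choose $\eps\in\Gamma$ with $0<\eps\leq\eps_0$. {\em For
incommensurate charges, eq.(\ref{S}) holds for every $\beta$.}

\subsection{The constant mode of a block}

The activity allowed by eq.(\ref{site}) may be extremely small. This is
compensated by the number of positions available in a large block. Let $B$
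be a square with $\ell$ sites on each side. Let $\zeta$ be the Gaussian
field on $B$ with $\sum_x\zeta_x=0$ and weight $\exp(-\En_B(\zeta)/4)$, and
put
\[
F_\ell(t)=\Ex\exp\sum_{x\in B}U(t+\zeta_x).
\]

\begin{Proposition}\label{block}
If $\ell=2^N$ is large enough, then $F_\ell(t)\succeq\Theta(\eps t)$.
\end{Proposition}

\Pf The form $\En_B$ is diagonalized by an orthonormal basis of products of
cosines $e_k$, $k\in\{0,\dots,\ell-1\}^2$. They satisfy
$e_k(x)^2\leq4/\ell^2$, and the eigenvalues are
\begin{equation}\label{eig}
\lambda_k=4\sin^2\frac{\pi k_1}{2\ell}+4\sin^2\frac{\pi k_2}{2\ell}
\geq4|k|^2/\ell^2 .
\end{equation}
Thus $\zeta=\sum_{k\neq0}(2/\lambda_k)^{1/2}g_ke_k$, with independent
standard Gaussian variables $g_k$.

For $0\leq p<N$, the $p$-th shell $2^p\leq|k|<2^{p+1}$ contains $3\cdot4^p$
modes, each with $2/\lambda_k\leq\ell^2/(2\cdot4^p)$. It therefore
contributes at most $6$ to the variance of $\zeta_x$. Let $\zeta^p$ be the
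sum of the shells $0,\dots,p$, and let $v_p(x)$ be the variance of
$\zeta^p_x$. Since $e^{6\eps^2}<2$, one has $e^{\eps^2v_p(x)}\leq2^{p+1}$.
We set
\[
\kappa_x=w\,\ell^{-2}e^{\eps^2v_{N-1}(x)/2},\qquad\mbox{so that}\quad
\kappa_x^2\leq w^2\ell^{-3},
\]
and take $\ell$ so large that $\kappa_x\leq\min(r_\eps,1/2)$ and
$\sum_x\kappa_x^2\leq1/4$. By eq.(\ref{site}) and Proposition \ref{gin}, one
has $F_\ell\succeq F_\ell$ and $F_\ell\succeq F'$, where
\[
F'(t)=\Ex\prod_{x\in B}\big(1+\kappa_x\cos(\theta+\eps\zeta_x)\big),\qquad
\theta=\eps t .
\]
Both weights have absolutely convergent Fourier series. By Proposition
\ref{comp} i) and eq.(\ref{villain}), it is enough to show that
$c_{F'}(\eps)\geq9/10$.

Let $Y=\sum_x\kappa_x\cos(\theta+\eps\zeta_x)$. Its conditional expectation
given the shells $0,\dots,p$ is
\[
Y_p=w\,\ell^{-2}\sum_xe^{\eps^2v_p(x)/2}\cos(\theta+\eps\zeta^p_x),
\]
with $Y_{N-1}=Y$ and $Y_{-1}=\Ex Y=w\cos\theta$. As a function of the $g_k$
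of the $p$-th shell, $Y_p$ has squared Lipschitz constant at most
\[
\eps^2w^2\ell^{-2}\,2^{p+1}\cdot\ell^2/(2\cdot4^p)=\eps^2w^22^{-p}.
\]
A function $X$ of standard Gaussian variables, with Lipschitz constant $b$,
satisfies $\Ex e^X\leq\exp(\Ex X+b^2/2)$ \cite{Le}. Integrating the shells
one at a time, from the last to the first, we get
$\Ex e^Y\leq\exp(w\cos\theta+\eps^2w^2)$. Jensen's inequality gives
$\Ex e^Y\geq e^{w\cos\theta}$. Moreover $\eps^2w^2\leq1/4$, and
$e^{y-y^2}\leq1+y\leq e^y$ for $|y|\leq1/2$. Hence
\[
e^{-1/4}\,e^{w\cos\theta}\leq F'(t)\leq e^{1/4}\,e^{w\cos\theta},
\]
and eq.(\ref{w}) gives $1-c_{F'}(\eps)\leq e^{1/2}/20<1/10$. \QED

\subsection{Exponential moments}

By eq.(\ref{Theta}), the weight $\Theta$ attaches an integer to each block.
These integers will be controlled by a Peierls argument, as is usual for
the discrete Gaussian model \cite{BW}. We give the proof because the value
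of the coupling matters. For a test function $f$, let $\|f\|_*$ be the
smallest number such that
\[
|(f,u)|\leq\|f\|_*\,\|\nabla u\|_1,\qquad
\|\nabla u\|_1\equiv\sum_{xy}|u_x-u_y|,
\]
for all finitely supported $u$. It is finite, since
$|u_x|\leq\|\nabla u\|_1$.

\begin{Proposition}\label{DG}
Let $n$ be the integer valued field, vanishing outside a square, with
weight $e^{-J\En(n)}$, $J=6/5$. There is a universal constant $C_1$ such
that
\[
\Ex\,e^{n(g)}\leq e^{C_1\|g\|_2^2}\qquad\mbox{if}\quad\|g\|_*\leq1/20 .
\]
\end{Proposition}

\Pf Rotation of the gradient by a right angle is a bijection between the
finitely supported integer functions and the finitely supported divergence
free integer flows on the dual lattice. We call such a function
$\gamma\neq0$ a {\em polymer} if its flow has connected support, and we put
$|\gamma|=\|\nabla\gamma\|_1\leq\En(\gamma)$.

Every configuration $n$ is in a unique way a sum of polymers whose flows
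have no common vertex, and $\En(n)=\sum\En(\gamma)$. These polymers vanish
outside the square, because its complement is connected. Deleting polymers
shows that a given family occurs with probability at most
$\prod e^{-J|\gamma|}$. The weight does not change if the sign of one
polymer is reversed. Therefore
\[
\Ex\,e^{n(g)}=\Ex\prod_{\gamma\ {\rm in}\ n}\big[1+(\cosh\gamma(g)-1)\big]
\leq\exp\sum_\gamma e^{-J|\gamma|}(\cosh\gamma(g)-1).
\]
By hypothesis, $\cosh\gamma(g)-1\leq\gamma(g)^2e^{|\gamma|/20}$.

Consider a polymer with $|\gamma|=k$. Its flow is traced by an Euler
circuit of $k$ steps. The circuit never reverses a step, since each bond is
used in one direction only. Hence there are at most $4\cdot3^{k-1}$ such
polymers up to translation. Each has $\|\gamma\|_1\leq k^3$, so that, by
Young's inequality, the sum of $\gamma(g)^2$ over its translates is at most
$k^6\|g\|_2^2$. We may thus take
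$C_1=\sum_k4\cdot3^{k-1}k^6e^{-23k/20}$, which is finite because
$\log3<23/20$. \QED

\begin{Proposition}\label{expmom}
Under condition (\ref{S}) there are $c_0,C_0>0$, independent of $\La$, such
that
\begin{equation}\label{bound}
\av{e^{\ph(f)}}_\La\leq e^{C_0\|f\|_2^2}\qquad\mbox{if}\quad\|f\|_*\leq c_0 .
\end{equation}
\end{Proposition}

\Pf We tile $\Z^2$ by blocks $B$ of the side $\ell$ given by Proposition
\ref{block}. By eq.(\ref{mono}) we may assume that $\La$ is a square made of
blocks and contains the support of $f$. On each block we write
$\ph=\psi_B+\zeta$ and $f=f^0+f^1$, where $\psi_B$ and $f^0$ are the block
averages. By eq.(\ref{eig}), $\ph(f^1)^2\leq\ell^2\|f\|_2^2\,\En(\ph)/4$, so
that eq.(\ref{mono}) gives
$\av{e^{2\ph(f^1)}}_\La\leq\exp(\ell^2\|f\|_2^2/2)$. By Schwarz'
inequality, it remains to bound $\av{e^{2\ph(f^0)}}_\La$.

On the lattice of blocks we put
\[
h_B=\frac\eps{2\pi}\,\psi_B,\qquad g_B=\frac{4\pi}\eps\sum_{x\in B}f_x,
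\qquad\mbox{so that}\quad2\ph(f^0)=h(g).
\]
Then $\|g\|_2\leq(4\pi\ell/\eps)\|f\|_2$. When a function of the blocks is
extended to a function constant on each block, the $\ell^1$ norm of its
gradient is multiplied by $\ell$. Hence also
$\|g\|_*\leq(4\pi\ell/\eps)\|f\|_*$. We choose $c_0=\eps/(80\pi\ell)$, so
that $\|g\|_*\leq1/20$.

Let $D$ be minus the Laplacian on the square of blocks, with zero boundary
conditions, so that $0<D\leq8$. For a coordinate unit vector ${\bf e}$,
Schwarz' inequality gives
\[
(\psi_{B+\ell{\bf e}}-\psi_B)^2\leq\frac1\ell\sum_{x\in B}\sum_{i=0}^{\ell-1}
(\ph_{x+(i+1){\bf e}}-\ph_{x+i{\bf e}})^2 .
\]
Summing over all blocks and both directions, we get
$(\psi,D\psi)\leq\En(\ph)$. With $J=6/5$ we define
\[
T=1-JD/\pi^2,\qquad A=JD\,T^{-1}.
\]
Since $8J<\pi^2$, one has $0<T\leq1$ and
$0<A\leq44D\leq(\pi^2/\eps^2)D$. It follows that
\[
\tfrac12\En(\ph)\geq\tfrac14\sum_B\En_B(\zeta)+\tfrac14(\psi,D\psi)
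\geq\tfrac14\sum_B\En_B(\zeta)+(h,Ah).
\]
By Proposition \ref{gin}, the expectation of $e^{h(g)}$ does not decrease if
$\En(\ph)/2$ is replaced by the last expression in eq.(\ref{field}). The
fields $\zeta$ of different blocks can then be integrated separately, and
$h$ has the weight $e^{-(h,Ah)}\prod_BF_\ell(\psi_B)$. By Propositions
\ref{block} and \ref{gin}, the expectation again does not decrease if
$F_\ell(\psi_B)$ is replaced by $\Theta(2\pi h_B)$.

By eq.(\ref{Theta}), the resulting weight is proportional to the sum, over
integer fields $n$, of $\exp(-(h,Ah)-\pi^2\|h-n\|_2^2)$. Since
$A+\pi^2=\pi^2T^{-1}$,
\[
(h,Ah)+\pi^2\|h-n\|_2^2=\pi^2(h-Tn,T^{-1}(h-Tn))+J(n,Dn).
\]
Thus $n$ is the field of Proposition \ref{DG}, and $h-Tn$ is an independent
Gaussian field of covariance $T/(2\pi^2)$. Inside the square, $T$ acts as
convolution with the symmetric probability distribution $p$ which has mass
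$J/\pi^2$ at each neighbour of the origin and the remaining mass at the
origin. Convolution with $p$ increases neither $\|\cdot\|_2$ nor
$\|\cdot\|_*$. Hence
\[
\av{e^{h(g)}}_\La\leq e^{\|g\|_2^2/(4\pi^2)}\;\Ex\,e^{n(p*g)}
\leq e^{(1+C_1)\|g\|_2^2}.
\]
\QED

By eqs.(\ref{mono}) and (\ref{bound}), as $\La\uparrow\Z^2$ the measures
$\av{\cdot}_\La$ converge, with all their moments, to a translation
invariant measure $\av{\cdot}$. We write $\Om(a)=\av{e^{i\ph(a)}}$ and
$G(x)=\av{\ph_0\ph_x}$. The second order term of eq.(\ref{bound}) gives, for
every test function,
\begin{equation}\label{var}
\av{\ph(f)^2}\leq2C_0\|f\|_2^2 .
\end{equation}

\section{Random cluster representation}

The density (\ref{field}) equals
$\prod_xe^{-2\ph_x^2+U(\ph_x)}\prod_{xy}e^{\ph_x\ph_y}$, so that it
describes a ferromagnet with an even single site weight. We write
$\ph_x=\sigma_xr_x$, with $r_x=|\ph_x|$, and use two standard inequalities.

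The first is Griffiths' inequality \cite{G,Si}. For non negative pair
couplings and arbitrary even single site weights, products of the variables
$\sigma_x,r_y$ have non negative expectations and covariances. In particular
$0\leq\av{\ph_x\ph_y}_\La\leq G(x-y)$. Applying eq.(\ref{var}) to the
indicator functions of large squares, we obtain
\begin{equation}\label{chi}
\sum_xG(x)\leq2C_0 .
\end{equation}
The second is a consequence of the FKG inequality \cite{N}. If the real
functions $X,X'$ have Lipschitz constants $b_x,b'_x$ in the variables
$\ph_x$, then
\begin{equation}\label{FKG}
|\Cov_\La(X,X')|\leq\sum_{x,y}b_x\,b'_y\,\av{\ph_x\ph_y}_\La .
\end{equation}

Given $r$, the signs form an Ising model, for which we use the random
cluster representation \cite{ES} (for the free field, see Ref.~\cite{Lu}).
Let $\omega$ be a set of bonds of $\La$, called open, and let $\#(\omega)$
be its number of clusters, isolated sites included. Let $P_\La$ be the
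probability measure on the pairs $(r,\omega)$ proportional to
\begin{equation}\label{FK}
2^{\#(\omega)}\prod_{xy\in\omega}(e^{2r_xr_y}-1)\;
\prod_{xy\subset\La}e^{-r_xr_y}\prod_{x\in\La}e^{-2r_x^2+U(r_x)}\,dr_x .
\end{equation}
The field $\ph$ is recovered by giving the clusters independent symmetric
signs. With $x\leftrightarrow y$ denoting connection by open bonds, one has
\[
\av{\sigma_x\sigma_y}_\La=P_\La(x\leftrightarrow y),\qquad
\av{\ph_x\ph_y}_\La=\Ex_\La(r_xr_y{\bf 1}_{x\leftrightarrow y}).
\]
We put $\tau(x)=\sup_\La P_\La(0\leftrightarrow x)$, the supremum being over
all finite sets.

\begin{Proposition}\label{tau}
i) $\sum_x\tau(x)<\infty$.

ii) The probability that $x_i\leftrightarrow y_i$ for $i=1,\dots,k$, the $k$
clusters being distinct, is at most $\prod_i\tau(y_i-x_i)$.
\end{Proposition}

\Pf i). Let $H_x$ be the sum of $\ph$ over the neighbours of $x$. The
conditional expectation of $\sigma_x$, given the other variables, is
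$s(H_x)$, where $s(H)$ is the mean of ${\rm sign}\,t$ for the density
proportional to $e^{-2t^2+U(t)+Ht}$. The function $s$ is odd. Its derivative
is the covariance of ${\rm sign}\,t$ and $t$, which is at most
$e^{\|U\|_\infty}/2$ by comparison with the Gaussian density.

For $|x|\geq2$, the variables $\ph_0,\ph_x$ are conditionally independent
given the others, so that
$\av{\sigma_0\sigma_x}_\La=\Cov_\La(s(H_0),s(H_x))$. The claim follows from
eqs.(\ref{FKG}) and (\ref{chi}).

ii). We condition on the union $W$ of the clusters of $x_1,\dots,x_{k-1}$
and on the restriction of $(r,\omega)$ to $W$. All the bonds leaving $W$ are
closed. By eq.(\ref{FK}), the conditional law is therefore that of the model
in $\La\setminus W$, with additional factors $e^{-t_yr_y}$. Here $t_y\geq0$
is the sum of $r_x$ over the neighbours of $y$ in $W$. By Griffiths'
inequality, $\av{\sigma_{x_k}\sigma_{y_k}}$ is non increasing in each $t_y$.
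The conditional probability that $x_k\leftrightarrow y_k$ outside $W$ is
thus at most $\tau(y_k-x_k)$, and we conclude by induction. \QED

To obtain exponential decay, we examine the cluster of the origin along its
outer boundary, on a large scale $L$. If the cluster carries a large total
amplitude there, it is suppressed by eq.(\ref{bound}). Otherwise, many long
pieces can be cut from it at a cost per piece which does not depend on $L$,
and it is suppressed by Proposition \ref{tau}.

\begin{Proposition}\label{decay}
There are $C,m>0$, independent of $\La$, such that
$P_\La(0\leftrightarrow x)\leq Ce^{-2m|x|}$.
\end{Proposition}

\Pf The number $K>0$ and the integer $L$ will be chosen at the end, in this
order.

1. {\em Contours.} Let $\Cl$ be the cluster of the origin. For $v\in\Z^2$
let $Q_v=Lv+\{0,\dots,L-1\}^2$, and let $X$ be the set of the $v$ such that
$Q_v$ meets $\Cl$. The set $X$ is finite and connected and contains $0$. The
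bonds between $X$ and the infinite component of its complement are dual to a
simple circuit around $X$, which we call the contour of $\Cl$. If
$0\leftrightarrow x$, its length is at least $|x|/L$. There are at most
$n3^n$ circuits of length $n$ around the origin.

Put $N_0=4\cdot23^2$ and fix such a circuit ${\cal L}$, of length $n>N_0$.
The bonds which it crosses have at least $n/4$ distinct inner endpoints. We
can therefore select, by a rule depending only on ${\cal L}$, a number
$k\geq n/N_0>1$ of these bonds $v_iv_i'$, with $v_i$ inside, $v_i'$ outside
and $|v_i-v_j|\geq12$ for $i\neq j$. We put
\[
B_i=\{y:|y-Lv_i|\leq5L\},\qquad S_i(R)=\{y:|y-Lv_i|=R\},\qquad
M_i=\sum_{y\in\Cl\cap B_i}r_y .
\]
The squares $B_i$ are disjoint, and $B_i$ contains $Q_{v_i}$ and $Q_{v_i'}$.
On the event $E$ that ${\cal L}$ is the contour of $\Cl$, the cluster meets
every $Q_{v_i}$ and no $Q_{v_i'}$.

2. {\em Large amplitudes.} Let $\delta=c_0/11^3$ and
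\[
f=\sum_{i=1}^kf_i,\qquad
f_i=\frac\delta L\Big({\bf 1}_{B_i}-\frac{|B_i|}{L^2}\,{\bf 1}_{Q_{v_i'}}\Big).
\]
Each $f_i$ has zero sum, and $|f_i|\leq11^2\delta/L$. On a square of side at
most $11L$, a function $u$ with average $\bar u$ satisfies
$\sum_y|u_y-\bar u|\leq11L\sum|\nabla u|$, the last sum being over the bonds
of the square. (Join each pair of points by a horizontal and a vertical
segment.) Hence $\|f\|_*\leq c_0$ and $\|f\|_2^2\leq c_0^2k$.

Given $(r,\omega)$, the expectation of $e^{\ph(f)}$ is the product, over all
clusters $\Cl'$, of $\cosh\sum_{y\in\Cl'}f_yr_y$. On $E$, the factor of
$\Cl$ is at least $\frac12\exp(\delta\sum_iM_i/L)$, and the other factors
are at least one. Eq.(\ref{bound}) then gives
\begin{equation}\label{fat}
P_\La\Big(E,\ \sum_iM_i\geq KLk/4\Big)\leq2\,e^{(C_0c_0^2-\delta K/4)k}.
\end{equation}

3. {\em Crossing clusters.} Let $\eta=16\sum_{|y|>L}\tau(y)$, which tends to
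zero as $L\to\infty$. The sum of $\tau(y'-y)$ over $|y|<2L$ and $|y'-y|>L$
is at most $L^2\eta$. Averaging over the $L^2$ pairs of integers
$a\in[L,2L)$, $b\in[3L,4L)$, we find a pair such that
\[
\sum_{y\in S_i(a)}\ \sum_{y'\in S_i(b)}\tau(y'-y)\leq\eta .
\]
Let $N_i(\omega)$ be the number of clusters which are contained in $B_i$ and
meet both $S_i(a)$ and $S_i(b)$. Clusters contained in different squares are
distinct. By Proposition \ref{tau} ii), for every $I\subset\{1,\dots,k\}$,
\begin{equation}\label{cross}
\Ex_\La\prod_{i\in I}N_i\leq\eta^{|I|}.
\end{equation}

4. {\em Small amplitudes.} Let $E_I$ be the event that $E$ occurs and
$M_i\leq KL/2$ for all $i\in I$. If $E$ occurs and $\sum_iM_i<KLk/4$, then
$E_I$ occurs for some $I$ with $|I|\geq k/2$.

Fix $r$, and let $(r,\omega)\in E_I$. For each $i\in I$, averaging over the
radius gives an integer $R_i\in[4L,5L)$ such that
\begin{equation}\label{cut}
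\sum_{y\in\Cl\cap(S_i(R_i)\cup S_i(R_i+1))}r_y\leq K .
\end{equation}
Choose a point of $\Cl\cap Q_{v_i}$, and let $\Cl_i$ be the set of the sites
joined to it by open bonds within the square $|y-Lv_i|\leq R_i$. All choices
are made by a fixed rule. Since $k>1$, the cluster $\Cl$ is not contained in
$B_i$, so that $\Cl_i$ reaches $S_i(R_i)$.

Let $\omega'$ be obtained from $\omega$ by closing, for each $i\in I$, the
bonds from $\Cl_i$ to $S_i(R_i+1)$. Then $\Cl_i$ is one of the clusters
counted by $N_i(\omega')$. It also determines $R_i$, which is the maximum of
$|y-Lv_i|$ over $\Cl_i$.

We now sum over the $\omega$ which lead to given $\omega'$ and
$(\Cl_i)_{i\in I}$, assuming that there is at least one. Since
$\#(\omega)\leq\#(\omega')$, the weight (\ref{FK}) of $\omega$ is at most
that of $\omega'$ times
$\prod_{yy'\in\omega\setminus\omega'}(e^{2r_yr_{y'}}-1)$. By eq.(\ref{cut}),
each bond of $\omega\setminus\omega'$ joins a site $y\in\Cl_i\cap S_i(R_i)$
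to a site $y'\in S_i(R_i+1)$ with $r_{y'}\leq K$. The set of the bonds with
this property is determined by $r$ and the $\Cl_i$. Each such $y$ belongs to
at most two of them, and the sum of $r_y$ over $\Cl_i\cap S_i(R_i)$ is at
most $K$. The sum of the above products over all subsets of these bonds is
therefore
\[
\prod_{yy'}e^{2r_yr_{y'}}\leq e^{4K^2|I|}.
\]
Summing over the $\Cl_i$ and over $\omega'$, integrating over $r$ and using
eq.(\ref{cross}), we obtain
\begin{equation}\label{thin}
P_\La(E_I)\leq e^{4K^2|I|}\;\Ex_\La\prod_{i\in I}N_i\leq(e^{4K^2}\eta)^{|I|}.
\end{equation}

5. {\em Choice of the constants.} Since $\delta$, $c_0$ and $C_0$ do not
depend on $L$, we can choose first $K$ and then $L$ so that
\[
e^{C_0c_0^2-\delta K/4}\leq9^{-N_0},\qquad
2\,(e^{4K^2}\eta)^{1/2}\leq9^{-N_0}.
\]
There are at most $2^k$ sets $I$, so that eqs.(\ref{fat}) and (\ref{thin})
give $P_\La(E)\leq3\cdot9^{-N_0k}\leq3\cdot9^{-n}$. For $|x|>N_0L$ it follows
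that $P_\La(0\leftrightarrow x)\leq3\sum_{n\geq|x|/L}n\,3^{-n}$. \QED

\section{Infinite volume states}

\subsection{Grounded walls}

The effective interaction of two test charges $a,b$, in units of the
temperature, is $-\log[\Om(a+b)/(\Om(a)\Om(b))]$. Its bilinear part is
$\sum a_xG(x-y)b_y$, so that $G$ is the screened Coulomb potential. We can
now prove the main result.

\begin{Proposition}\label{main}
Let the activities $z_j>0$ be arbitrary.

i) Let the charges be incommensurate and $\beta>0$ arbitrary or, more
generally, let $\beta q_*^2\leq\eps_0^2$. Then the measures $\av{\cdot}_\La$
converge to a translation invariant measure, and there are $C,C_0,m>0$ such
that
\begin{equation}\label{gap}
0\leq G(x)\leq Ce^{-m|x|}.
\end{equation}
For all real test charges $a,b$, with supports at distance $d$,
\begin{equation}\label{cluster}
|\Om(a+b)-\Om(a)\,\Om(b)|\leq2C\,\|a\|_1\|b\|_1\,e^{-md},\qquad
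\Om(a)\geq e^{-C_0\|a\|_2^2}.
\end{equation}
In particular, all the distribution functions of the gas cluster
exponentially, and the effective interaction of any two test charges decays
exponentially.

ii) There is a universal constant $\eps_1$ such that, if
$\beta q_*^2\geq\eps_1^2$, then $\av{\ph_0^2}_\La\to\infty$ as
$\La\uparrow\Z^2$.

Thus the field is delocalized at some temperature if and only if the charges
are commensurate.
\end{Proposition}

\Pf i). The limit was obtained in Section 3. By Schwarz' inequality,
\[
\av{\ph_0\ph_x}_\La\leq\av{\ph_0^2\ph_x^2}_\La^{1/2}\,
P_\La(0\leftrightarrow x)^{1/2}.
\]
The fourth moments are uniformly bounded by eq.(\ref{bound}), so that
eq.(\ref{gap}) follows from Proposition \ref{decay}. Since the measure is
even,
\[
\Om(a+b)-\Om(a)\Om(b)=\Cov(\cos\ph(a),\cos\ph(b))-\Cov(\sin\ph(a),\sin\ph(b)),
\]
and eq.(\ref{FKG}) gives the first bound in eq.(\ref{cluster}). By
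eq.(\ref{RS}), $\Om(a)\geq\Om(a/k)^{k^2}$. The right hand side tends to
$\exp(-\av{\ph(a)^2}/2)$ as $k\to\infty$, and eq.(\ref{var}) gives the second
bound.

ii). This is a consequence of the Fr\"ohlich-Spencer theorem \cite{FS} (for
zero boundary conditions see also Ref.~\cite{AHPS}). The theorem provides
$J_*>0$ such that, for $J\leq J_*$, the integer valued field with weight
$e^{-J\En(n)}$, vanishing outside $\La$, has $\Ex\,n_0^2\to\infty$.

Put $\gamma=\sqrt\beta\,q_*$ and multiply the density (\ref{field}) by
$\prod_xe^{\lambda\cos\gamma\ph_x}$. By Proposition \ref{gin}, this does not
increase $\av{\ph_0^2}_\La$. As $\lambda\to\infty$, the field concentrates on
$\ph=2\pi n/\gamma$, with $n$ integer valued. There $U$ is constant, and $n$
has the above weight with $J=2\pi^2/\gamma^2$. It suffices to take
$\eps_1^2=2\pi^2/J_*$. \QED

The arithmetic of the charges enters the proof of i) only through the choice
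of $\eps$ and the size of $r_\eps$ in eq.(\ref{site}). It affects our bound
on the screening length, but not its finiteness.

\subsection{Insulating walls}

Let $\La$ be a square, $\partial\La$ the set of its boundary sites and
$\La^\circ=\La\setminus\partial\La$. We consider the forms
${\cal A}=\En_\La+{\cal B}$ on $\R^\La$, where the quadratic form
${\cal B}\geq0$ depends only on the values on $\partial\La$ and vanishes on
constants. They include Neumann conditions (${\cal B}=0$) and periodic
conditions. They also include the infimum of $\En$ over all extensions of
$\ph$ to $\Z^2$, whose inverse on neutral charges is the logarithmic
potential of the whole lattice.

Let $\zeta$ be the Gaussian field, defined up to a constant, with weight
$e^{-{\cal A}/2}$. We put
\begin{equation}\label{mean}
\Xi^{\cal A}_\La(a)={\cal M}\;\Ex\exp\sum_{x\in\La}
\big[\,ia_x(t+\zeta_x)+U(t+\zeta_x)\big],\qquad
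\Om_\La^{\cal A}(a)=\frac{\Xi^{\cal A}_\La(a)}{\Xi^{\cal A}_\La(0)},
\end{equation}
with the ergodic mean taken in $t$. As in the functional integral of
Ref.~\cite{LMS}, the mean over the constant mode removes all terms with non
zero total charge and leads to a non regular state, that is, to a
discontinuous characteristic function. Thus eq.(\ref{mean}) is the sum
(\ref{Xi}), with potential ${\cal A}^{-1}$, restricted to
$\sum_x(\rho_x+a_x)=0$.

\begin{Proposition}\label{neutral}
Under the hypothesis of Proposition \ref{main} i), for any choice of the
forms ${\cal A}$ and for every test charge $a$,
\[
\lim_{\La\uparrow\Z^2}\Om_\La^{\cal A}(a)=
\begin{cases}\Om(a)&\mbox{if }\ \sum_xa_x\in\Gamma,\\
0&\mbox{otherwise.}\end{cases}
\]
In particular, the neutral gas and the grounded gas have the same
distribution functions in infinite volume.
\end{Proposition}

\Pf The second case follows from neutrality. For the first, we note that
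$\Om_\La^{\cal A}$ is the limit, as $\mu\downarrow0$, of the characteristic
function of the weight
$\exp(-{\cal A}(\ph)/2-\mu\|\ph\|_2^2+\sum_xU(\ph_x))$. This follows by
dominated convergence in the expansion in the activities. Proposition
\ref{gin} can therefore be applied. With $N$ denoting Neumann conditions, it
gives
\[
\Om^N_\La(a)\leq\Om^{\cal A}_\La(a)\leq\Om_{\La^\circ}(a)
\]
for $a$ supported in $\La^\circ$. It also shows that $\Om^N_\La$ increases
with the activities and with $\La$. The limit $\Om^N$ is thus translation
invariant, and the kernel (\ref{M}) formed with $\Om$ and $\Om'=\Om^N$ is of
positive type. We have to prove that $\Om^N(a)=\Om(a)$ if
$\sum_xa_x\in\Gamma$. The first two steps follow the uniqueness argument of
Ref.~\cite{MMP} for plane rotators.

1. {\em Equality of the densities.} We first compare the partition
functions. Let the Neumann field $\zeta$ vanish at a corner of $\La$, and
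let $\delta>0$. The boundary values of $\zeta$ have variance at most
$|\partial\La|$. For centred Gaussian variables, the probability that all
are bounded by $\delta$ is at least the product of the separate
probabilities \cite{Sk}. Hence $|\zeta|\leq\delta$ on $\partial\La$ with
probability $e^{-o(|\La|)}$. Given such boundary values, $\zeta$ is the free
field of $\La^\circ$ plus a harmonic function bounded by $\delta$.

The set of the $t$ with $|e^{i\alpha_jt}-1|\leq\delta$ for all $j$ has
positive lower density. Restricting eq.(\ref{mean}) to these $t$ and
$\zeta$, we find
\[
\log\Xi_\La^N(0)\geq\log\Xi_{\La^\circ}(0)-C'\delta|\La|-o(|\La|),
\]
where $C'$ depends only on $U$.

Now replace $U$ by $\lambda U$, $0\leq\lambda\leq1$, and let
$u(\lambda)\geq u^N(\lambda)$ be the expectations of $U(\ph_0)$ in the two
infinite volume states. Both partition functions equal one at $\lambda=0$.
Differentiating in $\lambda$ and using the monotonicity in the volume, we get
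\[
\log\Xi_{\La^\circ}(0)\geq|\La^\circ|\int_0^1u\,d\lambda,\qquad
\log\Xi^N_\La(0)\leq|\La|\int_0^1u^N\,d\lambda .
\]
Since $\delta$ is arbitrary, $u=u^N$ almost everywhere.

For $\lambda\geq1/2$, eq.(\ref{bound}) holds with the constants of
$\lambda=1/2$, by monotonicity in the activities. By eqs.(\ref{FKG}) and
(\ref{chi}), the derivative of $\av{U(\ph_0)}_\La$ in $\lambda$ is then
bounded by $2C_0\|U'\|_\infty^2$. Hence $u$ is continuous on $[1/2,1]$. Since
$u^N$ is non decreasing, $u^N(1)=u(1)$. Together with $\Om^N\leq\Om$, this
gives $\Om^N(\alpha_j\delta_x)=\Om(\alpha_j\delta_x)$ for all $j$ and $x$.

2. {\em Charges with values in $\Gamma$.} For $a=\alpha_j\delta_x$, the
expression (\ref{null}) vanishes. By Schwarz' inequality,
$M(a,2b+a)=M(-a,2b+a)$ for every $b$, that is,
\[
\Om(b+a)\,\Om^N(b)=\Om(b)\,\Om^N(b+a).
\]
Since $\Om>0$, the ratio $\Om^N/\Om$ is invariant under $b\to b\pm a$. It
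therefore equals one on all test charges with values in $\Gamma$.

3. {\em General charges.} Let $b$ have values in $\Gamma$, let $g$ be a test
function and let $\La$ be large. In both ensembles, the energy of
$\rho+b-\Delta g$ equals that of $\rho+b$ plus $(\rho+b,g)+\En(g)/2$. Hence
in both of them
\[
\av{e^{i\ph(b-\Delta g)}}=e^{-(b,g)-\En(g)/2}\,
\Big\langle e^{i\ph(b)}\exp\sum_x\big[U(\ph_x+ig_x)-U(\ph_x)\big]\Big\rangle .
\]
The last observable is an absolutely convergent series in the
$e^{i\ph(b')}$, with $b'$ taking values in $\Gamma$ and with coefficients
independent of $\La$. Thus $\Om^N(b-\Delta g)=\Om(b-\Delta g)$.

Finally, let $\sum_xa_x\in\Gamma$ and $b=(\sum_xa_x)\delta_0$. Then
$a-b=\nabla^*\xi$ for a finitely supported flow $\xi$. A square summable flow
with zero divergence and zero curl vanishes, by Fourier transformation.
Therefore the gradients of test functions and the finitely supported
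divergence free flows together span a dense subspace of the square summable
flows. For any $\delta>0$ we can thus write $a=b-\Delta g+\nabla^*\xi'$, with
$\xi'$ finitely supported and $\|\xi'\|_2\leq\delta$. Comparison with $U=0$
gives $\av{\ph(\nabla^*\xi')^2}\leq\delta^2$ in both ensembles, for large
$\La$. Hence $|\Om^N(a)-\Om(a)|\leq2\delta$. \QED

For $\sum_xa_x=0$, eq.(\ref{mean}) defines the law of the height differences
of a surface with free or periodic boundary conditions. Suppose that the
$\alpha_j$ are rationally independent, with $\nu\geq2$, and replace $U$ by
$2\sum_jz_j\cos(\alpha_jt+\theta_j)$, with arbitrary phases $\theta_j$. A
neutral configuration contains, for each $j$, equal numbers of particles of
charges $\alpha_j$ and $-\alpha_j$, so that the phases cancel. By Proposition
\ref{neutral}, the height differences converge in law to those of the measure
$\av{\cdot}$. At every temperature, their variance $2G(0)-2G(x-y)$ is
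therefore bounded and approaches its limit exponentially fast.

\end{document}
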